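\documentclass{amsproc}
\usepackage{amssymb,amsmath,hyperref}
\allowdisplaybreaks

\newcommand{\CO}{\mathcal{O}}
\newcommand{\RF}{\mathrm{F}}
\newcommand{\RN}{\mathrm{N}}
\newcommand{\BQ}{\mathbb{Q}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\adj}{\operatorname{adj}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\hgt}{\operatorname{ht}}
\newcommand{\nd}{\mathrm{d}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\fe}{\mathfrak{e}}
\newcommand{\ff}{\mathfrak{f}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\CK}{\mathcal{K}}
\newcommand{\CL}{\mathcal{L}}
\newcommand{\CR}{\mathcal{R}}
\newcommand{\CX}{\mathcal{X}}
\newcommand{\CY}{\mathcal{Y}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
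\numberwithin{equation}{section}

\begin{document}

\title[Spectral Large Sieve and Primes of a Number Field]{On the Spectral Large Sieve and the Level of Distribution of Primes in a Number Field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the prime elements of any number field have level of distribution $5/8$ with triply well-factorable weights. This crosses the square-root barrier over every number field, in particular for the Gaussian primes, and matches the best exponent known for the rational primes. The main tool is a large sieve inequality for the exceptional spectrum of $\mathrm{SL}_2$, valid in any signature.
\end{abstract}

\maketitle

\section{Introduction}

The best-known consequence of the spectral large sieve of Deshouillers and Iwaniec \cite{DI} is the theorem of Bombieri, Friedlander, and Iwaniec \cite[Theorem 10]{BFI}. It says that, with well-factorable weights, the primes up to $x$ are equidistributed in a fixed residue class to moduli as large as $x^{4/7-\varepsilon}$ (see also the earlier work of Fouvry and Iwaniec \cite{FI}). This is beyond the range $x^{1/2}$ of the Riemann hypothesis. For triply well-factorable weights, the exponent was raised to $3/5$ by Maynard \cite{Maynard}, to $66/107$ by Lichtman \cite{Lichtman}, and to $5/8$ by Pascadi \cite{Pascadi}.

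Watt \cite{Watt1,Watt2} carried the theory of \cite{DI} over to $\BQ(i)$, and Qi \cite{Qi} sharpened Watt's inequality to the strength of the rational one. Their applications concern $L$-functions. For the primes of a field other than $\BQ$, the mean value theorems known to us, such as those of Huxley \cite{Huxley3}, Hinz \cite{Hinz}, and Baier and Molla \cite{BaierMolla}, have exponent at most $1/2$.

Here we reach the exponent $5/8$ over every number field, with no restriction on the degree, the signature, or the class number. The argument also gives a short proof of Pascadi's theorem, and a variant of it that appears to be new even over $\BQ$.

\subsection{Notation}\label{sec: notation}

Let $\RF$ be a number field of degree $d$ with ring of integers $\CO$. Put $\RF_\infty=\prod_{v|\infty}\RF_v$ and $d_v=[\RF_v:\mathbb R]$. Gothic letters denote non-zero ideals, and $\RN$ is the absolute norm. All implied constants may depend on $\RF$.

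For $z\in \RF_\infty$, put $\|z\|=\max_v|z_v|^d$, and write $z\sim X$ if $|z_v|^d\asymp X$ for all $v$. For a function $w$ on $\RF_\infty$, put $w_X(z)=w(z/X^{1/d})$. We use the following standard facts without comment. A principal ideal of norm $X$ has a generator $z\sim X$. An ideal $\fq$ has $O(\prod X_v^{d_v}/\RN\fq)$ non-zero elements with $|z_v|\leqslant X_v$. A non-zero integer of norm $x^{O(1)}$ has $x^{o(1)}$ divisors $z$ with $\|z\|\leqslant x^{O(1)}$.

A \emph{weight of level $Q$} is a function $\lambda$ on integral ideals that vanishes for $\RN\fq>Q$. It is \emph{well-factorable}, or \emph{triply well-factorable}, if for every factorization of $Q$ into two, or three, real numbers $Q_i\geqslant1$ it is a Dirichlet convolution of $1$-bounded weights of levels $Q_i$.

Define the Ramanujan sum and the transform of a weight by
\[
\rho_\fe(u)=\sum_{\fq|\fe,\ \fq|u}\mu(\fe/\fq)\,\RN\fq,\qquad \widehat\lambda(\fe)=\sum_{\fq:\ \fe|\fq}\frac{\lambda(\fq)}{\RN\fq}.
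\]
Then
\begin{equation}\label{eq: D}
D(\lambda;u):=\sum_{\fq|u}\lambda(\fq)=\sum_\fe\widehat\lambda(\fe)\rho_\fe(u),\qquad \lambda(\fq)=\RN\fq\sum_{\fe:\ \fq|\fe}\mu(\fe/\fq)\widehat\lambda(\fe).
\end{equation}
Write $\lambda=\lambda^{\leqslant R}+\lambda^{>R}$, where the transforms of the two parts are the restrictions of $\widehat\lambda$ to $\RN\fe\leqslant R$ and to $\RN\fe>R$. The weight $\lambda^{\leqslant R}$ has level $R$. If $\lambda\ll x^{o(1)}$ has level at most $x$, then $\widehat\lambda(\fe)\ll x^{o(1)}/\RN\fe$, and both parts are $\ll x^{o(1)}$.

Finally, let $\pi(x)$ count the totally positive prime elements $p\in\CO$ with $\|p\|\leqslant x$, and let $\pi(x;\fq,a)$ count those with $p\equiv a \pmod{\fq}$. Fix $a\in\CO\smallsetminus\{0\}$, and define
\[
\mathcal E(x;\fq)=\pi(x;\fq,a)-\frac{\pi(x)}{\varphi(\fq)}
\]
if $\fq$ is prime to $a$, and $\mathcal E(x;\fq)=0$ otherwise.

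\subsection{Main Results}

\begin{thm}\label{thm: primes}
Let $x\geqslant2$ and $A,\varepsilon>0$. If $\lambda$ is triply well-factorable of level at most $x^{5/8-\varepsilon}$, then
\begin{equation}\label{eq: main 1}
\sum_\fq\lambda(\fq)\,\mathcal E(x;\fq)\ll\frac{x}{(\log x)^A}.
\end{equation}
If $\lambda$ is well-factorable of level at most $x^{1/2-\varepsilon}$, then
\begin{equation}\label{eq: main 2}
\sum_{\RN\fs\leqslant x^{1/8-\varepsilon}}\bigg|\sum_\fq\lambda(\fq)\,\mathcal E(x;\fq\fs)\bigg|\ll\frac{x}{(\log x)^A}.
\end{equation}
The implied constants depend only on $\RF$, $a$, $A$, and $\varepsilon$.
\end{thm}

For $\RF=\BQ$, the bound \eqref{eq: main 1} is the theorem of Pascadi \cite{Pascadi}. The total weight in \eqref{eq: main 2} is well-factorable, so over $\BQ$ it is covered by \cite{BFI} up to total level $x^{4/7-\varepsilon}$; see \cite{FG,Yang} for other mixed weights. It need not have the factor of level $x^{1/4}$ that is used in \cite{Pascadi}.

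Both bounds come from a bilinear estimate with a power saving. For $0<\varepsilon<1/10$, call $\lambda$ \emph{$\varepsilon$-admissible} if for every $1\leqslant Y\leqslant x^{2/5}$ we may write $\lambda=\gamma*\gamma'*\nu$, with $1$-bounded weights supported on ideals prime to $a$, of respective levels
\[
Y,\qquad x^{1/2-\varepsilon}/Y,\qquad x^{1/8-\varepsilon}.
\]

\begin{thm}\label{thm: bilinear}
Let $\lambda$ be $\varepsilon$-admissible. Let $0<\eta\leqslant\varepsilon/2$, $R=x^\eta$, and $x^\eta\leqslant N\leqslant x^{2/5}$. Fix an integral ideal $\fa$. Let $\alpha_m$ and $\beta_n$ be $1$-bounded sequences, supported on $m\in\fa^{-1}$ with $0<\|m\|\ll x/N$ and on $n\in\fa$ with $n\sim N$. Then, for some $\delta=\delta(\RF,\varepsilon,\eta)>0$,
\[
\sum_m\sum_n\alpha_m\beta_n\,D(\lambda^{>R};mn-a)\ll x^{1-\delta}.
\]
\end{thm}

\subsection{Divisor Sums on the Determinant Equation}

Let $C,E,H,L,S,U\geqslant1$, put $J=U/C$, and assume that
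\begin{equation}\label{eq: ranges}
E\leqslant S,\qquad S^4\leqslant U,\qquad 1\leqslant J\leqslant S^2,\qquad L\leqslant S^2 .
\end{equation}
Let $k\in\CO$ with $0<\|k\|\ll H$. Let $\CL$ be a set of totally positive integers $\ell\sim L$ that generate distinct prime ideals not dividing $k$. Fix $\omega\in C_c^\infty(\RF_\infty)$ and $w\in C_c^\infty(\RF_\infty^\times)$.

\begin{prop}\label{prop: det}
For each $\ell\in\CL$, let $\nu_\ell$ be a $1$-bounded weight of level $S$, supported on ideals prime to $\ell$, such that
\begin{equation}\label{eq: balanced}
|\widehat\nu_\ell(\fe)|\leqslant 1/(E+\RN\fe).
\end{equation}
Put $b_\ell(u)=\omega_U(u)D(\nu_\ell;u)$ and
\[
B(j,\ell)=\sum_{u_1c_2-u_2c_1=k\ell}w_C(c_1)w_C(c_2)\,b_\ell(u_1)\overline{b_\ell(u_2)}\,\overline{b_\ell(u_1+jc_1)}\,b_\ell(u_2+jc_2),
\]
with all variables in $\CO$. Then
\[
\sum_{j\in\CO}\bigg|\sum_{\ell\in\CL}B(j,\ell)\bigg|\ll H^{O(1)}LU^{2+o(1)}\bigg(\frac1J+\frac1E+\Big(\frac{S^4}{U\sqrt L}\Big)^{2/3}\bigg).
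\]
\end{prop}

This takes the place of the bounds for sums of Kloosterman sums in \cite{BFI,Maynard,Lichtman,Pascadi}.

\subsection{Discussion on the Method}

As in those works, we apply the Cauchy--Schwarz inequality twice. We regard the two steps as shifts along the columns and then along the rows of a $2\times2$ matrix, and we do not pass to exponential sums. This is why units and ideal classes cause little trouble. In the critical range $U\approx x^{1/2}$, and the condition $S^4\leqslant U$ gives $5/8=1/2+1/8$. The main term is removed at the outset by truncating \eqref{eq: D}, in the spirit of Drappeau \cite{Drappeau}.

On the spectral side, we follow Grimmelt and Merikoski \cite{GM} in bounding an automorphic kernel by lattice-point counts. Lemma \ref{lem: kernel} is a number-field version of their Theorem 1.1, and they anticipated that such bounds would apply to primes in progressions. Thus the Kuznetsov formula and the Bessel integrals of \cite{Watt1,Qi} are not needed. The auxiliary primes $\ell$ deal with moduli whose first factor is smaller than it is allowed to be. Over $\BQ$, Pascadi met the same difficulty and overcame it with another large sieve inequality of Watt.

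We do not improve the exponent $5/8$ over $\BQ$, and we do not treat general well-factorable weights of level beyond $x^{1/2}$.

\section{Spectral Large Sieve for $\SL_2$ over a Number Field}

Let $G=\SL_2(\RF_\infty)$, with a fixed Haar measure, and let $K=\prod K_v$ be its standard maximal compact subgroup. Let $|g_v|$ be the operator norm, so that $g_v$ moves the base point of $\mathbb H^{d_v+1}$ by the distance $2\log|g_v|$. Put
\[
\|g\|=\max_v|g_v|^d,\qquad \hgt(g)=\prod_v|g_v|^{d_v}.
\]
For a $K$-type $\tau$, let $|\tau|$ be $1$ plus the largest absolute value of its weights.

Let $\Gamma$ be a congruence subgroup of $\SL_2(\CO)$. All bounds in this section are uniform in $\Gamma$. Let $L^2_0$ be the orthogonal complement of the constants in $L^2(\Gamma\backslash G)$. For $\sigma=\otimes\,\sigma_v$ in the spectrum of $L_0^2$, each $\sigma_v$ is either tempered, in which case we put $\theta_v=0$, or a complementary series with parameter $\theta_v>0$. The normalization is such that $1/2$ corresponds to the trivial representation. By Blomer and Brumley \cite{BB}, $\theta_v\leqslant7/64$. We only use
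\[
\theta_v\leqslant \frac 1 6,\qquad\text{and hence}\qquad \theta_\sigma:=\frac1d\sum_vd_v\theta_v\leqslant\frac16 .
\]

Put $s_v=d_v(1/2-\theta_v)$. A complementary series $\sigma_v$ acts on functions on the sphere $\mathbb S^{d_v}$, with the $s_v$-th power of the Poisson kernel as multiplier. On harmonics of degree $l$, the square of the unitary norm is $(d_v-s_v)_l/(s_v)_l$ times that of the $L^2$-norm. This ratio lies between $1$ and $O(1+l)$. For unit vectors $\xi,\xi'\in\sigma$ of types $\tau,\tau'$, we have
\begin{equation}\label{eq: decay}
|\langle\sigma(g)\xi,\xi'\rangle|\ll(|\tau||\tau'|)^{O(1)}\prod_v|g_v|^{-2s_v}\log(2|g_v|).
\end{equation}
At tempered places this is the bound of \cite{CHH}. At the other places, one bounds the harmonics by their suprema and is left with the spherical function.

Let $\CY$ be a finite family of points of $G$, with coefficients $|a_y|\leqslant1$. For a function $\phi$ supported on $\|g\|\leqslant2$, form the Poincar\'e series
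\[
P\phi(g)=\sum_{y\in\CY}a_y\sum_{\gamma\in\Gamma}\phi(y^{-1}\gamma g).
\]
For $Y\geqslant1$ and a large constant $c_0=c_0(\RF)$, put
\[
\CK(\CY,Y)=\sum_{y,y'\in\CY}\ \sum_{\substack{\gamma\in\Gamma\\ \|y^{-1}\gamma y'\|\leqslant c_0Y}}\frac1{\hgt(y^{-1}\gamma y')}.
\]

\begin{lem}\label{lem: sieve}
Suppose that $|\phi|\leqslant1$ and that $\phi$ has right $K$-type $\tau$. Let $\mathrm m$ be the spectral measure of the projection of $P\phi$ to $L^2_0$. Then
\[
\int Y^{2\theta_\sigma}\,\nd \mathrm m(\sigma)\ll|\tau|^{O(1)}\,\CK(\CY,Y).
\]
\end{lem}

\begin{proof}
Let $e^r=Y^{1/d}$, and let $V$ be a set of infinite places. Let $T_V$ be the operator that, at each $v\in V$, translates on the right by $\mathrm a_v=\mathrm{diag}(e^{r/2},e^{-r/2})$ and then projects to the $K_v$-invariants. We claim that for all $\kappa\in K$,
\begin{equation}\label{eq: upper}
\|T_V(\kappa\cdot P\phi)\|_2^2\ll\CK(\CY,Y)\prod_{v\in V}e^{-d_vr}.
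\end{equation}
Indeed, $|T_V(\kappa\cdot P\phi)(g)|\ll\sum_y\sum_\gamma\psi(y^{-1}\gamma g)$ with $\psi=\prod\psi_v$. For $v\in V$, the function $\psi_v$ is $e^{-d_vr}$ times the indicator of a hyperbolic ball of radius $r+O(1)$. For $v\notin V$, it is the indicator of a bounded ball. Two balls of radius $r+O(1)$, with centers $2\log|g_v|$ apart, meet inside a ball of radius $r-\log|g_v|+O(1)$ about the midpoint. So for $v\in V$ we have $\psi_v*\psi_v(g_v)\ll e^{-d_vr}|g_v|^{-d_v}$, with support in $|g_v|\ll e^r$. Unfolding yields \eqref{eq: upper}.

If $r<1$ or $|\tau|>e^r$, the case $V=\varnothing$ already proves the lemma. Otherwise, let $\sigma$ be non-tempered exactly at the places in $V$, and let $\xi\in\sigma$ have type $\tau$. By Schur's lemma,
\[
\int_K\|T_V\sigma(\kappa)\xi\|^2\,\nd\kappa=\|\xi\|^2\prod_{v\in V}\frac{\|\xi_v^\circ\|^2}{\dim\tau_v},
\]
where $\xi_v^\circ$ is the $\tau_v$-component of $\sigma_v(\mathrm a_v^{-1})1$. With $t=\tanh(r/2)$ and the polar angle $\vartheta$,
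\[
\sigma_v(\mathrm a_v^{-1})1=\Big(\frac{1-t^2}{1-2t\cos\vartheta+t^2}\Big)^{s_v}=(1-t^2)^{s_v}\sum_{n\geqslant0}t^nC_n^{s_v}(\cos\vartheta).
\]
We have $s_v\geqslant d_v/3>(d_v-1)/2$. Hence, by Gegenbauer's connection formula, $C_n^{s_v}$ is a non-negative combination of the zonal harmonics $\cos l\vartheta$ (if $d_v=1$) or $P_l(\cos\vartheta)$ (if $d_v=2$). Keeping only the term $n=l$, we obtain
\[
\|\xi_v^\circ\|\gg(1-t^2)^{s_v}t^l/(1+l)\gg e^{-s_vr}/|\tau|,
\]
since $l\leqslant|\tau|\leqslant e^r$. Now $\prod_{v\in V}e^{-2s_vr}=Y^{2\theta_\sigma}\prod_{v\in V}e^{-d_vr}$. The lemma follows on comparing with \eqref{eq: upper} and summing over $V$.
\end{proof}

\begin{lem}\label{lem: kernel}
Let $f\in C^\infty(G)$ be supported on $\|g\|\leqslant X$, where $X\geqslant 2$. Suppose that its mixed left and right Lie derivatives, up to a certain order depending only on $\RF$, are bounded by $1$. For $i=1,2$, let $\CY_i$ be a family as above and let $Y_i\geqslant1$. Then
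\begin{multline*}
\sum_{y_1\in\CY_1}\sum_{y_2\in\CY_2}\overline{a}_{y_1}a_{y_2}\bigg(\sum_{\gamma\in\Gamma}f(y_1^{-1}\gamma y_2)-\frac{\int_Gf}{\vol(\Gamma\backslash G)}\bigg)\\
\ll X^{1+o(1)}\Big(1+\frac{X}{\sqrt{Y_1Y_2}}\Big)^{1/3}\sqrt{\CK(\CY_1,Y_1)\,\CK(\CY_2,Y_2)}.
\end{multline*}
\end{lem}

\begin{proof}
By a parametrix for a power of the Laplacian on $G$ (see \cite[\S4]{Arthur}), $f$ is a sum of four functions
\[
g\mapsto\iint\overline{\phi_1(g_1)}\,f'(g_1^{-1}gg_2)\,\phi_2(g_2)\,\nd g_1\nd g_2 .
\]
Here $f'$ is a Lie derivative of $f$. The $\phi_i$ are fixed functions supported on $\|g\|\leqslant2$, with any prescribed finite number of derivatives. By unfolding, such a function contributes
\[
\int_Gf'(g)\langle g\cdot\xi_2,\xi_1\rangle\,\nd g,
\]
where $\xi_i$ is the projection to $L_0^2$ of the Poincar\'e series of $\phi_i$ over $\CY_i$.

Decompose $\phi_i$ into right $K$-types $\tau_i$. The components are still supported on $\|g\|\leqslant2$, and they decay like a large power of $|\tau_i|$. So we may fix the types and allow a loss of $(|\tau_1||\tau_2|)^{O(1)}$. The integral of the product in \eqref{eq: decay} over $\|g\|\leqslant X$ is at most
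\[
X^{1+2\theta_\sigma+o(1)}\leqslant X^{1+o(1)}\big(1+X/\sqrt{Y_1Y_2}\big)^{1/3}Y_1^{\theta_\sigma}Y_2^{\theta_\sigma}.
\]
It remains to apply Cauchy--Schwarz over the spectrum, and then Lemma \ref{lem: sieve}.
\end{proof}

\section{Proof of Proposition \ref{prop: det}}

In this section, $\lessapprox$ denotes an inequality up to a factor $O(H^{O(1)}U^{o(1)})$. Note that $\|k^{-1}\|\ll H^d$, and that $B(j,\ell)=0$ unless $\|j\|\ll J$.

First let $j=0$. By the divisor bound, the terms with $u_1u_2\neq0$ contribute $\lessapprox UC$ to $B(0,\ell)$, and the other terms contribute $\lessapprox CS^2$. The total over $\ell$ is $\lessapprox LU^2/J$. From now on $j\neq0$, and we replace the absolute value by a unimodular coefficient depending on $j$.

\subsection{Reduction to Congruence Subgroups}

Open the four divisor sums, and fix $\fs_1,\dots,\fs_4$ of norm at most $S$. Only those $\ell$ that are prime to these ideals occur. Let $\CX_j$ be the lattice of integral matrices
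\[
g=\begin{pmatrix}u_1&u_2\\c_1&c_2\end{pmatrix},\qquad u_1\in\fs_1,\quad u_2\in\fs_2,\quad u_1+jc_1\in\fs_3,\quad u_2+jc_2\in\fs_4,
\]
and let $\CX_j(n)$ be its subset of determinant $n$. We have to sum
\[
W_j(g)=w_C(c_1)w_C(c_2)\,\omega_U(u_1)\overline{\omega_U(u_2)}\,\overline{\omega_U(u_1+jc_1)}\,\omega_U(u_2+jc_2)
\]
over $\CX_j(k\ell)$. Put
\[
\CR=\begin{pmatrix}\CO&\fs_2\cap\fs_4\\ \fs_1\cap\fs_3&\CO\end{pmatrix},\qquad\Gamma=\CR\cap\SL_2(\CO).
\]
Direct multiplication shows that $\CX_j\CR\subset\CX_j$, and that $\adj(g)g'\in\CR$ for $g,g'\in\CX_j$. Hence two elements of $\CX_j(k)$ that are congruent modulo $k\CX_j$ lie in the same coset $g\Gamma$. Thus
\begin{equation}\label{eq: cosets}
|\CX_j(k)/\Gamma|\leqslant(\RN k)^4\lessapprox1 .
\end{equation}

The group $\Gamma$ maps onto $\SL_2(\CO/\ell)$. So we may choose a set $\mathcal H_\ell\subset\mathrm{diag}(1,\ell)\Gamma$ of $\RN\ell+1$ matrices whose kernels modulo $\ell$ are the distinct lines in $(\CO/\ell)^2$. Each $g\in\CX_j(k\ell)$ has rank one modulo $\ell$. If $h\in\mathcal H_\ell$ has the same kernel, then $gh^{-1}=g\adj(h)/\ell$ is integral, and it lies in $\CX_j$ because $\ell$ is prime to the $\fs_i$. Consequently
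\[
\CX_j(k\ell)=\bigsqcup_{g\in\CX_j(k)/\Gamma}\ \bigsqcup_{h\in\mathcal H_\ell}g\,\Gamma h .
\]

Choose $\sqrt\ell\in\RF_\infty^\times$, and put $\mathrm t=\mathrm{diag}(J^{1/2d},kJ^{-1/2d})$. Define two families in $G$ by
\[
\CY_1=\big\{g^{-1}\mathrm t:\ 0<\|j\|\ll J,\ g\in\CX_j(k)/\Gamma\big\},\qquad \CY_2=\big\{h/\sqrt\ell:\ h\in\mathcal H_\ell\big\},
\]
where $\ell$ runs over the elements of $\CL$ prime to the $\fs_i$. Then
\[
W_j(g\gamma h)=f_{j,\ell}(y_1^{-1}\gamma y_2),\qquad f_{j,\ell}(g')=W_j(\sqrt\ell\,\mathrm t\,g').
\]
Let $X=\sqrt{UC/L}$. Then $f_{j,\ell}(g')$ is a fixed smooth function of $\mathrm{diag}(1,k)g'/X^{1/d}$, of compact support, and of the parameters $j/J^{1/d}$ and $\sqrt\ell/L^{1/2d}$. These parameters lie in compact subsets of $\RF_\infty$ and $\RF_\infty^\times$. We expand in a rapidly convergent Fourier series in the parameters. Each Fourier coefficient is supported on $\|g'\|\lessapprox X$. Its Lie derivatives of bounded order are $\lessapprox1$, since Lie derivatives are linear vector fields in the matrix entries.

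We may therefore apply Lemma \ref{lem: kernel}, absorbing the values $\nu_\ell(\fs_i)$ into the coefficients on $\CY_2$. It replaces the sum over $\CX_j(k\ell)$ by the main term
\begin{equation}\label{eq: main term}
(\RN\ell+1)\,\frac{|\CX_j(k)/\Gamma|}{\vol(\Gamma\backslash G)}\int_Gf_{j,\ell}.
\end{equation}
By Cauchy--Schwarz over the $\fs_i$, the total error is
\begin{equation}\label{eq: error}
\lessapprox X\Big(1+\frac X{\sqrt{Y_1Y_2}}\Big)^{1/3}\bigg(\sum_{\fs_1,\dots,\fs_4}\CK(\CY_1,Y_1)\bigg)^{1/2}\bigg(\sum_{\fs_1,\dots,\fs_4}\CK(\CY_2,Y_2)\bigg)^{1/2}.
\end{equation}

\subsection{The Main Term}

The integral matrices of determinant $k$ form $\lessapprox1$ cosets $g_0\SL_2(\CO)$. By strong approximation, $|\CX_j(k)/\Gamma|/[\SL_2(\CO):\Gamma]$ is the sum over $g_0$ of the probability that $g_0\kappa$ satisfies the four congruences, for a Haar-random $\kappa\in\SL_2(\widehat\CO)$. Also $\int_G|f_{j,\ell}|\lessapprox X^2$. So the weighted sum of \eqref{eq: main term} over the $\fs_i$ is $\lessapprox UC\max_{g_0}|\mathfrak S|$, where
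\[
\mathfrak S=\int D(\nu_\ell;z_1)\overline{D(\nu_\ell;z_2)}\,\overline{D(\nu_\ell;z_3)}D(\nu_\ell;z_4)\,\nd\kappa,\qquad\begin{pmatrix}z_1&z_2\\z_3&z_4\end{pmatrix}=\begin{pmatrix}1&0\\1&j\end{pmatrix}g_0\kappa .
\]
The last matrix has determinant $jk$, and the content of each of its rows divides $k$.

Fix $0<s<1/4$. By \eqref{eq: balanced}, $|\widehat\nu_\ell(\fe)|\leqslant E^{-s}\RN\fe^{s-1}$. For a prime $\fp$ of norm $p$, put $\phi_0=1$ and
\[
\phi_i=p^{-i}\rho_{\fp^i}=\mathbf 1_{\fp^i}-p^{-1}\mathbf 1_{\fp^{i-1}}\qquad(i\geqslant1).
\]
Then \eqref{eq: D} gives
\[
|\mathfrak S|\leqslant E^{-4s}\prod_\fp\ \sum_{i_1,\dots,i_4\geqslant0}p^{s(i_1+\dots+i_4)}|I_\fp(\boldsymbol i)|,\qquad I_\fp(\boldsymbol i)=\int\prod_{n=1}^4\phi_{i_n}(z_n)\,\nd\kappa_\fp .
\]
A coordinate of a random primitive vector lies in $\fp^i$, for $i\geqslant1$, with probability $p^{1-i}/(p+1)$. Hence $|I_\fp(\boldsymbol i)|\leqslant2p^{\mathrm{ord}_\fp k-\max i_n}$, and every Euler factor is $O_s(p^{\mathrm{ord}_\fp k})$.

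Now suppose $\fp\nmid jk$. Then $(z_n)$ is uniformly distributed among the matrices of a given unit determinant. Two entries in the same row or column cannot both lie in $\fp$. Two diagonally opposite entries lie in $\fp^i$ and $\fp^{i'}$ with probability at most $p^{-i-i'}$. So $|I_\fp(\boldsymbol i)|\leqslant16p^{-(i_1+\dots+i_4)}$. When $i_1+\dots+i_4=1$, we have exactly $|I_\fp(\boldsymbol i)|=1/p(p+1)$. The Euler factor is therefore $1+O(p^{-3/2})$.

Taking $s$ close to $1/4$, we get $\mathfrak S\lessapprox1/E$. After summation over $j$ and $\ell$, the main terms contribute $\lessapprox LU^2/E$.

\subsection{The Error Term}

Choose $Y_1=S^4/J$ and $Y_2=S^4/L^2$. In each $\CK(\CY_i,Y_i)$, we restrict every $|(y^{-1}\gamma y')_v|$ to a dyadic range. There are $\lessapprox1$ such ranges, and on each of them the height is $\asymp Z$, with $1\leqslant Z\ll Y_i$.

Consider $\CY_1$. For $g\in\CX_j(k)$ and $g'\in\CX_{j'}(k)$, put
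\[
M=g\gamma\adj(g'),\qquad M'=\begin{pmatrix}1&j\\0&1\end{pmatrix}M\begin{pmatrix}1&-j'\\0&1\end{pmatrix}.
\]
These are integral matrices of determinant $k^2$, and
\[
M_{12}\in\fs_1\fs_2,\qquad M'_{12}=M_{12}+jM_{22}-j'M_{11}-jj'M_{21}\in\fs_3\fs_4 .
\]
By \eqref{eq: cosets}, it suffices to count the tuples $(\fs_1,\dots,\fs_4,j,j',M)$. Since $y^{-1}\gamma y'=\mathrm t^{-1}M\mathrm t/k$, the entry $M_{12}$ has $\lessapprox JZ$ possible values, and each other entry has $\lessapprox Z$. The same holds for $M'$. By the divisor bound, there are $\lessapprox Z^2+JZ$ matrices $M$, of which $\lessapprox Z$ have $M_{12}=0$. We distinguish three cases.
\begin{itemize}
\item If $M_{12}M'_{12}\neq0$, there are $\lessapprox1$ choices of the $\fs_i$. This gives $\lessapprox J^2(Z^2+JZ)$ tuples.
\item If exactly one of $M_{12}$ and $M'_{12}$ is zero, there are $\lessapprox S^2J^2Z$ tuples.
\item If both are zero, then $j(M_{22}-j'M_{21})=j'M_{11}\neq0$ determines $j$. This gives $\lessapprox S^4JZ$ tuples.
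\end{itemize}
Dividing by $Z$ and using $J\leqslant S^2$, we obtain
\[
\sum_{\fs_1,\dots,\fs_4}\CK(\CY_1,Y_1)\lessapprox J^2Y_1+J^3+S^2J^2+S^4J\ll S^4J .
\]

Next consider $\CY_2$. Here $y^{-1}\gamma y'=M/\sqrt\ell\sqrt{\ell'}$, where $M=\adj(h)\gamma h'\in\CR$ has determinant $\ell\ell'$. Suppose that the determinant of a matrix in $\CR$ is fixed and non-zero, and that each entry has $O(Z')$ possible values. By separating the cases in which none, one, or both of the off-diagonal entries vanish, we see that the matrix and the $\fs_i$ can be chosen in
\[
\lessapprox Z'^2+S^2Z'+S^4\ll Z'^2+S^4
\]
ways. If $M\not\equiv0\pmod\ell$, the image of $M$ modulo $\ell$ is the kernel of $h$. So $M$ determines $h$, and then $h'$ and $\gamma$. In this case we take $Z'=LZ$. If $M\equiv0\pmod\ell$, then $\ell=\ell'$, and $M$ arises $O(L)$ times. In this case we count $M/\ell\in\Gamma$ with $Z'=Z$. Altogether
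\[
\sum_{\fs_1,\dots,\fs_4}\CK(\CY_2,Y_2)\lessapprox L^2(L^2Y_2+S^4)\ll L^2S^4 .
\]

Finally, $X\sqrt J=U/\sqrt L$ and $X/\sqrt{Y_1Y_2}=U\sqrt L/S^4\geqslant1$. Hence \eqref{eq: error} is
\[
\lessapprox\sqrt L\,US^4\Big(\frac{U\sqrt L}{S^4}\Big)^{1/3}=LU^2\Big(\frac{S^4}{U\sqrt L}\Big)^{2/3},
\]
and Proposition \ref{prop: det} follows.

\section{Proof of Theorem \ref{thm: bilinear}}

\subsection{Moduli below the Square Root}

\begin{lem}\label{lem: BV}
Keep the notation of Theorem \ref{thm: bilinear}. Let $\lambda_0\ll x^{o(1)}$ be a weight of level $x^{1/2-\varepsilon/2}$, supported on ideals prime to $a$. Then
\[
\sum_m\sum_n\alpha_m\beta_nD(\lambda_0^{>R};mn-a)\ll x^{1-\eta/2+o(1)}.
\]
\end{lem}

\begin{proof}
Let $\fe$ be prime to $a$. Expanding the congruences in $\rho_\fe$ into characters and checking prime by prime, we find
\[
\rho_\fe(z-a)=\sum_{\substack{\ff\fg=\fe\\(\ff,\fg)=1}}\frac{\mu(\fg)\rho_\fg(z)}{\varphi(\fg)}\,\frac{\RN\ff}{\varphi(\ff)}\sideset{}{^\star}\sum_{\chi\,(\mathrm{mod}\,\ff)}\chi(z)\overline\chi(a),
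\]
where the star restricts to primitive characters of $(\CO/\ff)^\times$. Choose a finite id\`ele $\varpi$ generating $\fa$. Then $\tilde m=m\varpi$ and $\tilde n=n/\varpi$ lie in $\widehat\CO$, and $\chi(mn)=\chi(\tilde m)\chi(\tilde n)$. The large sieve of Huxley \cite{Huxley1} reads
\[
\sum_{\RN\ff\leqslant P}\ \sideset{}{^\star}\sum_{\chi\,(\mathrm{mod}\,\ff)}\bigg|\sum_{n\in\fa,\ \|n\|\ll N}\beta_n\chi(\tilde n)\bigg|^2\ll(P^2+N)\sum_n|\beta_n|^2 .
\]
Its proof applies to any fixed fractional ideal, because distinct additive frequencies with denominators of norm at most $P$ are $\gg P^{-2}$ apart for $\|\cdot\|$.

Fix a square-free $\fg$, and split the sums according to $\fg_1=(\tilde m,\fg)$ and $\fg_2=(\tilde n,\fg)$. Then $|\rho_\fg(mn)|/\varphi(\fg)=1/\varphi(\fg/[\fg_1,\fg_2])$, and the product of the two $\ell^2$-norms is $O(\sqrt{x/\RN(\fg_1\fg_2)})$. So the terms with $\RN\ff\asymp P$ contribute
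\[
\ll\frac{x^{1/2+o(1)}}{P\,\RN\fg^{3/2}}\sqrt{(P^2+x/N)(P^2+N)}\ll\frac{x^{1+o(1)}}{\RN\fg^{3/2}}\Big(\frac P{\sqrt x}+\frac1{\sqrt N}+\frac1P\Big).
\]
It remains to sum over $\fg$ and over dyadic $P$ with $1+R/\RN\fg\ll P\leqslant x^{1/2-\varepsilon/2}$.
\end{proof}

\subsection{Preparation}

Let $H$ be a sufficiently small power of $x$, in terms of $\RF$, $\varepsilon$, and $\eta$. Factor $\lambda=\gamma*\gamma'*\nu$ with $Y=N/H^3$. By linearity, we may assume that $\gamma$ and $\gamma'$ are each supported in one ideal class, on norms in $(Q_1/2,Q_1]$ and $(Q_2/2,Q_2]$, where $Q_1\leqslant Y$ and $Q_2\leqslant x^{1/2-\varepsilon}/Y$. Put
\[
U=\frac x{Q_1Q_2},\qquad C=NQ_2,\qquad L=\frac N{HQ_1},\qquad E=\frac{U}{x^{1/2+\varepsilon/2}},\qquad S=x^{1/8}.
\]
Then $UC=xHL$, $L\geqslant H^2$, $E\geqslant R$, and $C\leqslant H^3x^{1/2-\varepsilon}$. Hence
\begin{equation}\label{eq: sizes}
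U\geqslant Lx^{1/2+\varepsilon}/H^2,\qquad J\geqslant Lx^{2\varepsilon}/H^5,\qquad E\geqslant Lx^{\varepsilon/2}/H^2 .
\end{equation}

For any weights $\xi$ and $\xi'$, we have
\[
\widehat{\xi*\xi'}(\fe)=\sum_\fg\frac{\xi(\fg)}{\RN\fg}\,\widehat{\xi'}\big(\fe/(\fe,\fg)\big).
\]
So the vanishing of a transform on $\RN\fe\leqslant E$ is preserved under convolution. In particular,
\[
\lambda^{>R}=(\gamma*\gamma'*\nu^{\leqslant E})^{>R}+\gamma*\gamma'*\nu^{>E}.
\]
Lemma \ref{lem: BV} handles the first term, as $Q_1Q_2E=x^{1/2-\varepsilon/2}$. The second term vanishes unless $E<x^{1/8-\varepsilon}$. In that case $U\leqslant x^{5/8}$, so $L\leqslant J\leqslant U^2/x\leqslant S^2$, and \eqref{eq: ranges} holds.

We now pass from ideals to elements. Write the ideals in the supports of $\gamma$ and $\gamma'$ as $q\fb_1^{-1}$ and $r\fb_2^{-1}$, with fixed integral ideals $\fb_i$ and chosen generators $q\sim Q_1$ and $r\sim Q_2$. Fix a positive integer $n_0\in\fa\fb_1\fb_2$. Rename $n_0m$ and $n_0a$ as $m$ and $a$. Let $\nu$ now denote the convolution of $\nu^{>E}$ with the point mass at $n_0(\fb_1\fb_2)^{-1}$. Then $\nu\ll x^{o(1)}$ has level $S$, and $\widehat\nu(\fe)\ll x^{o(1)}/(E+\RN\fe)$. It remains to estimate
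\[
T=\sum_{mn-qru=a}\alpha_m\beta_n\gamma_q\gamma'_r\,\omega_U(u)D(\nu;u).
\]
Here all variables lie in $\CO$, and $\omega$ equals $1$ on a set large enough to make $\omega_U(u)$ redundant. Note that $u\neq0$, since $n\nmid a$ for large $x$.

By the prime ideal theorem for narrow classes, there is a set $\CL$ of $\gg L/\log L$ totally positive $\ell\sim L$ that generate distinct prime ideals. Let $T_\ell$ be obtained from $T$ by deleting those $n$, $r$, and ideals in the support of $\nu$ that are divisible by $\ell$. There are $O(x^{1+o(1)})$ terms, and each is deleted for $x^{o(1)}$ values of $\ell$. Hence
\begin{equation}\label{eq: average}
T=\frac1{|\CL|}\sum_{\ell\in\CL}T_\ell+O\big(x^{1+o(1)}/L\big).
\end{equation}
The transform of the resulting weight $\nu_\ell$ is $\widehat\nu(\fe)-\widehat\nu(\ell\fe)$ if $\ell\nmid\fe$, and is zero otherwise. So $\nu_\ell$ meets the hypotheses of Proposition \ref{prop: det}, up to a factor $x^{o(1)}$.

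\subsection{The Two Shifts}

Put $y=ru$. In $T_\ell$, group the solutions of $mn-qy=a$ according to $m$, $q$, and the class of $n$ modulo $q\ell$. For given $m$ and $q$, at most $\RN(a\ell)$ classes occur. So there are $O(xQ_1L/N)=O(x/H)$ groups. Apply Cauchy--Schwarz, and extend the sum over $m$ to all of $\CO$. Two solutions in the same group satisfy
\[
n_1-n_2=h\ell q,\qquad y_1-y_2=h\ell m,\qquad n_2y_1-n_1y_2=ah\ell,
\]
for some $h\in\CO$ with $\|h\|\ll H$. The terms with $h=0$ add up to $O(x^{1+o(1)})$ by the divisor bound. Thus
\begin{equation}\label{eq: first CS}
|T_\ell|^2\ll\frac xH\bigg(x^{1+o(1)}+\sum_{0<\|h\|\ll H}|T_\ell(h)|\bigg),
\end{equation}
where $T_\ell(h)$ collects the terms with a given $h$.

Fix $h\neq0$ and put $k=ah$. No $\ell\in\CL$ divides $k$, since $L\geqslant H^2$. We eliminate $q$ and $m$. The conditions on $q$ involve only $n_1$ and $n_2$. The integrality of $m$ means that $y_1\equiv y_2\pmod{h\ell}$. Modulo $\ell$, this follows from the determinant equation, because $n_1\equiv n_2\not\equiv0\pmod\ell$. With $c_1=n_1r_2$ and $c_2=n_2r_1$, we arrive at
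\[
|T_\ell(h)|\leqslant\sum_{\substack{n_1,n_2\sim N\\ n_1\neq n_2,\ \ell|n_1-n_2}}\ \sum_{\substack{r_1,r_2\sim Q_2\\ \ell\,\nmid\, c_1c_2}}\Bigg|\sum_{\substack{u_1c_2-u_2c_1=k\ell\\ r_1u_1\equiv r_2u_2\,(\mathrm{mod}\,h)}}b_\ell(u_1)\overline{b_\ell(u_2)}\Bigg|.
\]

For any pair $(c_1,c_2)$, split the solutions $(u_1,u_2)$ of the determinant equation into classes modulo $k\CO\cdot(c_1,c_2)$, and put
\[
V_\ell(c_1,c_2)=\sum_{\text{classes}}\bigg|\sum_{(u_1,u_2)\in\text{class}}b_\ell(u_1)\overline{b_\ell(u_2)}\bigg|^2 .
\]
If $\ell\nmid c_1c_2$ and there is a solution, then the ideal $(c_1,c_2)$ divides $k$, so there are at most $(\RN k)^2$ classes. The congruence modulo $h$ depends only on the class. Hence the inner sum in the bound for $T_\ell(h)$ is at most $\RN k\sqrt{V_\ell(c_1,c_2)}$ in absolute value.

There are $O(x^{o(1)}C^2)$ tuples $(\ell,n_1,n_2,r_1,r_2)$, since $\ell$ divides $n_1-n_2\neq0$. Each triple $(\ell,c_1,c_2)$ arises from $x^{o(1)}$ of them. Choose $w\geqslant0$ with $w_C\geqslant1$ on the range of the $c_i$. A second application of Cauchy--Schwarz gives
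\begin{align*}
\bigg(\sum_{\ell\in\CL}|T_\ell(h)|\bigg)^2&\ll x^{o(1)}H^2C^2\sum_{\ell\in\CL}\ \sum_{c_1,c_2\in\CO}w_C(c_1)w_C(c_2)V_\ell(c_1,c_2)\\
&=x^{o(1)}H^2C^2\sum_{j\in k\CO}\ \sum_{\ell\in\CL}B(j,\ell).
\end{align*}
By Proposition \ref{prop: det} and \eqref{eq: sizes}, this is $\ll H^{O(1)}(UC)^2x^{-\varepsilon/2+o(1)}$. Since $UC=xHL$, it follows from \eqref{eq: average} and \eqref{eq: first CS} that
\[
|T|^2\ll x^{2+o(1)}\big(H^{-1}+H^{O(1)}x^{-\varepsilon/4}\big).
\]
As $H$ is a small power of $x$, this proves Theorem \ref{thm: bilinear}.

\section{Proof of Theorem \ref{thm: primes}}

We may assume that $\varepsilon$ is small, and we may restrict all weights and their factors to ideals prime to $a$. In \eqref{eq: main 2}, we replace the absolute values by a unimodular weight on $\fs$. In both cases the total weight is $\varepsilon/2$-admissible. So it suffices to prove \eqref{eq: main 1} for every $\varepsilon$-admissible $\lambda$. Note that $|\lambda|\leqslant\tau_3$.

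Let $\eta>0$ be small in terms of $\RF$ and $\varepsilon$, and put $R=x^\eta$. We treat $\lambda^{\leqslant R}$ and $\lambda^{>R}$ separately.

\subsection{Small Moduli}

The theorem of Hinz \cite{Hinz} (see also \cite[\S2]{CHLPT}) gives, for small $\eta$ and every $A$,
\[
\sum_{\RN\fq\leqslant x^\eta}|\mathcal E(x;\fq)|\ll x(\log x)^{-A}.
\]
By \eqref{eq: D}, $\lambda^{\leqslant R}(\fq)\ll\tau_3(\fq)(\log x)^{O(1)}$. Together with Cauchy--Schwarz and the trivial bound $\mathcal E(x;\fq)\ll x/\varphi(\fq)$, this proves \eqref{eq: main 1} for $\lambda^{\leqslant R}$. Moreover,
\[
\sum_\fq\frac{\lambda^{>R}(\fq)}{\varphi(\fq)}=\sum_{\RN\fe>R}\widehat\lambda(\fe)\frac{\mu^2(\fe)}{\varphi(\fe)}\ll\frac{x^{o(1)}}R .
\]
So it remains to save a power of $x$ in $\sum_pD(\lambda^{>R};p-a)$, where $p$ runs over the primes counted by $\pi(x)$.

\subsection{Large Moduli}

Let $\Delta\leqslant x^\eta$ be a power of $x$ that is small in terms of the $\delta$ in Theorem \ref{thm: bilinear}. Let $\psi$ be a smooth function supported on $[1/\Delta,1]$ and equal to $1$ on $[2/\Delta,1-1/\Delta]$, with $\psi^{(i)}\ll_i\Delta^i$. For totally positive $z$, put
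\[
\Theta(z)=\frac1{\log\RN z}\prod_v\psi\big(|z_v|/x^{1/d}\big),
\]
and put $\Theta(z)=0$ otherwise. We have $D(\lambda^{>R};u)\ll x^{o(1)}$ for $0<\|u\|\ll x$, and $D(\lambda^{>R};0)\ll x^{5/8}$. So, up to an error $O(x^{1+o(1)}/\Delta)$, our sum equals
\[
\sum_{z\in\CO}\Lambda((z))\,\Theta(z)\,D(\lambda^{>R};z-a).
\]

We use Heath-Brown's identity \cite{HB}, which holds verbatim for ideals. It writes $\Lambda$, on norms up to $x$, as a combination of $O_\eta(1)$ convolutions of $O_\eta(1)$ factors. Each factor is $1$, $\log\RN$, or $\mu$ restricted to norms up to $x^\eta$. Localize the norm of each factor by a smooth dyadic partition of unity.

Suppose first that some product $\mathfrak n$ of the factors has norm $\asymp N$, with $x^\eta\leqslant N\leqslant x^{2/5}$. Fix its ideal class, write $\mathfrak n=n\fa^{-1}$ with a chosen $n\sim N$, and put $m=z/n\in\fa^{-1}$. Mellin inversion on $\RF_\infty^\times$ separates the variables in $\Theta(mn)$, at a cost of $\Delta^{O(1)}$. By Theorem \ref{thm: bilinear}, the contribution is $\ll\Delta^{O(1)}x^{1-\delta+o(1)}$, which is acceptable.

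Otherwise, one or two factors have norm $\gg x^{2/5}$ and carry smooth coefficients, and the product $\fd$ of the other factors has norm $\ll x^\eta$. Fix $\fd$. We count the $z\equiv a\pmod\fq$, for $\fq$ prime to $a$ and of norm at most $x^{5/8}$. There are none unless $\fq$ is prime to $\fd$, so assume that it is.

With one large factor, $z$ runs over $\fd$ with a smooth weight. By Poisson summation, the count is $\mathcal M/\RN\fq$ up to a negligible error. Here and below, $\mathcal M\ll x^{1+o(1)}/\RN\fd$ is independent of $\fq$.

With two large factors, write one of them as $n\fa^{-1}$, and select the generators $n$ by a smooth partition of unity for the action of $\CO^\times$. We obtain a smooth sum over $n\in\fa$ and $m\in\fd\fa^{-1}$, with
\[
mn\equiv a\ (\mathrm{mod}\,\fq),\qquad n\sim N,\qquad\|m\|\ll x/N,\qquad x^{2/5}\ll N\ll x^{3/5}.
\]
Both lattices become free of rank one modulo $\fq$, and we apply Poisson summation in both variables. The zero frequency gives $\mathcal M\varphi(\fq)/\RN\fq^2$. The other frequencies $(h_1,h_2)$ carry Kloosterman sums modulo $\fq$. By the Weil bound over number fields \cite{BM}, these are $\ll\RN\fq^{1/2+o(1)}\RN(h_1,h_2,\fq)^{1/2}$. Up to a factor $x^{O(\eta)}$, there are $N\,\RN\fq/x$ relevant non-zero values of $h_1$, and $\RN\fq/N$ of $h_2$. Hence the error is
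\[
\ll x^{O(\eta)}\big(\RN\fq^{1/2}+x^{3/5}\RN\fq^{-1/2}\big).
\]
Its sum over $\fq$ and $\fd$, against $|\lambda^{>R}(\fq)|$, is $O(x^{15/16+O(\eta)})$.

In both cases the main term has the form $\mathcal M\,g(\fq)/\RN\fq$, where $g$ is multiplicative and $g(\fp^i)=g(\fp)$ for $i\geqslant1$. We have $g(\fp)=0$ for $\fp|\fd$, and $|1-g(\fp)|\leqslant1/\RN\fp$ otherwise. Therefore
\[
\sum_\fq\lambda^{>R}(\fq)\frac{g(\fq)}{\RN\fq}=\sum_{\RN\fe>R}\widehat\lambda(\fe)\,(\mu*g)(\fe)\ll x^{o(1)}\sum_{\RN\fe>R}\frac{\RN(\fe,\fd)}{\RN\fe^2}\ll\frac{x^{o(1)}}R .
\]
After summation over $\fd$, the main terms contribute $O(x^{1+o(1)}/R)$. Every case saves a power of $x$, and Theorem \ref{thm: primes} is proved.

\begin{thebibliography}{99}

\bibitem{Arthur} J. Arthur, \emph{A trace formula for reductive groups I}, Duke Math. J. 45 (1978), 911--952.

\bibitem{BaierMolla} S. Baier and E. A. Molla, \emph{A Bombieri--Vinogradov theorem for sectors in real quadratic number fields}, arXiv:2509.03657.

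\bibitem{BB} V. Blomer and F. Brumley, \emph{On the Ramanujan conjecture over number fields}, Ann. of Math. 174 (2011), 581--605.

\bibitem{BFI} E. Bombieri, J. B. Friedlander, and H. Iwaniec, \emph{Primes in arithmetic progressions to large moduli}, Acta Math. 156 (1986), 203--251.

\bibitem{BM} R. W. Bruggeman and R. J. Miatello, \emph{Estimates of Kloosterman sums for groups of real rank one}, Duke Math. J. 80 (1995), 105--137.

\bibitem{CHLPT} A. Castillo, C. Hall, R. J. Lemke Oliver, P. Pollack, and L. Thompson, \emph{Bounded gaps between primes in number fields and function fields}, Proc. Amer. Math. Soc. 143 (2015), 2841--2856.

\bibitem{CHH} M. Cowling, U. Haagerup, and R. Howe, \emph{Almost $L^2$ matrix coefficients}, J. Reine Angew. Math. 387 (1988), 97--110.

\bibitem{DI} J.-M. Deshouillers and H. Iwaniec, \emph{Kloosterman sums and Fourier coefficients of cusp forms}, Invent. Math. 70 (1982), 219--288.

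\bibitem{Drappeau} S. Drappeau, \emph{Sums of Kloosterman sums in arithmetic progressions, and the error term in the dispersion method}, Proc. London Math. Soc. 114 (2017), 684--732.

\bibitem{FG} \'E. Fouvry and F. Grupp, \emph{On the switching principle in sieve theory}, J. Reine Angew. Math. 370 (1986), 101--126.

\bibitem{FI} \'E. Fouvry and H. Iwaniec, \emph{Primes in arithmetic progressions}, Acta Arith. 42 (1983), 197--218.

\bibitem{GM} L. Grimmelt and J. Merikoski, \emph{Weighted averages of $\SL_2(\mathbb R)$ automorphic kernel, Part I: non-oscillatory functions}, arXiv:2505.00489.

\bibitem{HB} D. R. Heath-Brown, \emph{Prime numbers in short intervals and a generalized Vaughan identity}, Canad. J. Math. 34 (1982), 1365--1377.

\bibitem{Hinz} J. G. Hinz, \emph{A generalization of Bombieri's prime number theorem to algebraic number fields}, Acta Arith. 51 (1988), 173--193.

\bibitem{Huxley1} M. N. Huxley, \emph{The large sieve inequality for algebraic number fields}, Mathematika 15 (1968), 178--187.

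\bibitem{Huxley3} M. N. Huxley, \emph{The large sieve inequality for algebraic number fields III}, J. London Math. Soc. 3 (1971), 233--240.

\bibitem{Lichtman} J. D. Lichtman, \emph{Primes in arithmetic progressions to large moduli, and Goldbach beyond the square-root barrier}, arXiv:2309.08522.

\bibitem{Maynard} J. Maynard, \emph{Primes in arithmetic progressions to large moduli II: well-factorable estimates}, Mem. Amer. Math. Soc. 306 (2025).

\bibitem{Pascadi} A. Pascadi, \emph{On the exponents of distribution of primes and smooth numbers}, arXiv:2505.00653.

\bibitem{Qi} Z. Qi, \emph{On the spectral large sieve inequality for $\mathrm{PGL}_2(\mathbb Z[i])\backslash\mathrm{PGL}_2(\mathbb C)$}, arXiv preprint, 2024.

\bibitem{Watt1} N. Watt, \emph{Spectral large sieve inequalities for Hecke congruence subgroups of $\SL(2,\mathbb Z[i])$}, J. Number Theory 140 (2014), 349--424.

\bibitem{Watt2} N. Watt, \emph{Weighted spectral large sieve inequalities for Hecke congruence subgroups of $\SL(2,\mathbb Z[i])$}, Funct. Approx. Comment. Math. 48 (2013), 213--376.

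\bibitem{Yang} Z. Yang, \emph{Convolution-type Bombieri--Vinogradov theorem with well-factorable weights, and its applications}, arXiv:2608.13299.

\end{thebibliography}

\end{document}
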